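\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{de}[theo]{Definition}

\newcommand{\Hig}{\mathrm{Hig}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}

\title{$W^*$-superrigidity of the Higman groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

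\begin{document}
\maketitle

\begin{abstract}
We prove that Higman's group is $W^*$-superrigid: every countable group with the same von Neumann algebra is isomorphic to it. The same holds for all generalized Higman groups on at least five generators, and for those on four generators whose Baumslag--Solitar relations have positive exponents. These groups are in fact superrigid for von Neumann equivalence, which is implied both by measure equivalence and by isomorphism of group von Neumann algebras. The main ingredient is a finiteness property of operator-valued maps to the boundary of a tree, which replaces the barycenter argument of measured group theory.

As applications, we determine all finite-index bimodules over the factors of the classical Higman groups, and show that these groups are determined by their reduced $C^*$-algebras.
\end{abstract}

\section{Introduction}

\subsection{Context and main theorems}

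For $k\ge 4$, the group
\[\Hig_k=\langle a_i,\ i\in\Z/k\Z\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\rangle\]
is infinite and has no proper subgroup of finite index. Higman used $\Hig_4$ in 1951 to produce a finitely generated infinite simple group \cite{Hig}. We show that $\Hig_k$ can be recovered from its von Neumann algebra.

The von Neumann algebra $L(G)$ of a countable group is generated by the left translations $u_g$ of $\ell^2(G)$. It can forget a great deal: all nontrivial amenable groups with infinite conjugacy classes (ICC) give the same algebra \cite{Con}. The group $G$ is \emph{$W^*$-superrigid} if $L(\Lambda)\cong L(G)$ implies $\Lambda\cong G$. The first examples are generalized wreath products found by Ioana, Popa and Vaes \cite{IPV}. Later ones include left-right wreath products \cite{BV}, certain amalgams \cite{CI,CDD}, and wreath-like products with property (T) \cite{CIOS}. See \cite{Zho,CK} for recent developments around property (T). The groups in \cite{IPV,BV,CI,CDD,CIOS} were constructed for this purpose, and their rigidity comes from property (T) or from commuting nonamenable subgroups. Neither is present in $\Hig_k$, which is assembled from solvable groups.

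We work with the \emph{generalized Higman groups} of Horbez and Huang \cite{HH}. Given $k\ge4$ and a family $\sigma=(m_i,n_i)_{i\in\Z/k\Z}$ of pairs of integers with $0<|m_i|<|n_i|$, let
\[\Hig_\sigma=\langle a_i,\ i\in\Z/k\Z\mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i}\rangle.\]
Up to inverting generators, this covers all nonzero exponents with $|m_i|\neq|n_i|$. Let $F_\sigma$ be the group of all $\rho\in\Z/k\Z$ such that $a_i\mapsto a_{i+\rho}$ defines an automorphism. By Britton's lemma, this means that $(m_{i+\rho},n_{i+\rho})=\pm(m_i,n_i)$ for all $i$. Put $\widehat{\Hig}_\sigma=\Hig_\sigma\rtimes F_\sigma$. Our results hold under the assumption
\begin{equation}\label{hyp}\tag{H}
k\ge5,\qquad\text{or}\qquad k=4\ \text{ and }\ m_in_i>0\ \text{ for all } i,
\end{equation}
which includes all the groups $\Hig_k$.

\begin{theo}\label{theo:W}
Let $G=\Hig_\sigma$ satisfy \eqref{hyp}. Let $\Lambda$ be a countable group, let $t>0$, and let $\alpha$ be a $*$-isomorphism from $L(\Lambda)$ onto the amplification $L(G)^t$.

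Then $t=1$, and there are an isomorphism $\delta:\Lambda\to G$, a character $\chi:\Lambda\to\mathbb{T}$ and a unitary $w\in L(G)$ such that $\alpha(u_\lambda)=\chi(\lambda)\,w^*u_{\delta(\lambda)}w$ for all $\lambda\in\Lambda$.
\end{theo}

We prove this through a rigidity theorem for a much coarser relation, introduced by Ishan, Peterson and Ruth \cite{IPR}. A \emph{fundamental domain} for an action of a group on a von Neumann algebra is a projection whose translates sum to $1$. A \emph{coupling} between countable groups $G$ and $\Lambda$ is a nonzero von Neumann algebra $\cM$, with a faithful normal semifinite trace $\Tr$ and a trace-preserving action of $G\times\Lambda$, in which each factor has a fundamental domain of finite trace. The groups are \emph{von Neumann equivalent} if a coupling exists. Measure equivalence is the case where $\cM$ is commutative. An isomorphism $L(G)\cong L(\Lambda)$ gives a coupling with $\cM=B(\ell^2(G))$.

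\begin{theo}\label{theo:vNE}
Let $\Hig_\sigma$ satisfy \eqref{hyp}, and let $\Lambda$ be a countable group which is von Neumann equivalent to $\Hig_\sigma$.

Then there is a homomorphism $\Lambda\to\widehat{\Hig}_\sigma$ with finite kernel and finite-index image.
\end{theo}

The closest earlier result is the theorem of Horbez and Huang \cite[Theorem~1.1]{HH}, which treats commutative couplings for $k\ge5$. They also prove $W^*$-superrigidity for free ergodic probability measure-preserving \emph{actions} of these groups. That proof goes through the Cartan subalgebra of the crossed product and does not apply to $L(G)$. For von Neumann equivalence, several approximation properties are known to be invariants \cite{IPR}, and Drimbe and Vaes found uncountably many equivalence classes using rigidity theorems for products and graph products \cite{DV}.

\paragraph*{Open questions.} We do not know whether the sign condition can be removed when $k=4$. It is used only in Proposition~\ref{prop:centered}. Our method also leaves open whether $L(\Hig_k)$ embeds into itself with infinite index.

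\subsection{Some consequences}

For the classical groups we have $F_\sigma=\Z/k\Z$, and the absence of finite quotients gives a complete description of the symmetries of the factor. A bimodule has \emph{finite index} if its left and right dimensions are finite.

\begin{cor}\label{cor:classical}
Let $k\ge4$ and $G=\Hig_k$.
\begin{enumerate}
\item Every finite-index $L(G)$-$L(G)$-bimodule is a direct sum of copies of the $k$ bimodules $\ell^2(G\rho)$, with $\rho\in\Z/k\Z$.
\item The factor $L(G)$ has trivial fundamental group, and $\mathrm{Out}(L(G))\cong\Z/k\Z$.
\item If $\Lambda$ is a countable group and $C^*_r(\Lambda)\cong C^*_r(G)$, then $\Lambda\cong G$.
\end{enumerate}
\end{cor}

\subsection{Proof ingredients}

The overall plan is the one introduced by Furman \cite{Fur} and developed by Kida \cite{Kid1}, which is also followed in \cite{HH}. Everything is deduced from a description of self-couplings.

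\begin{theo}\label{theo:self}
Let $G=\Hig_\sigma$ satisfy \eqref{hyp}, and let $\cM$ be a coupling of $G$ with itself.

Then there are projections $\Pi(\gamma)\in\cM$, indexed by $\gamma\in\widehat{\Hig}_\sigma$ and with sum $1$, such that $(g,h)\Pi(\gamma)=\Pi(g\gamma h^{-1})$ for all $g,h\in G$.
\end{theo}

\subsubsection{Ellipticity}

The group $G$ acts on $k$ trees. The main step is to show that each generator $a_i$ of the second copy of $G$, seen through the coupling, is elliptic in each tree of the first copy (Theorem~\ref{theo:tree}). The idea is as follows. A non-elliptic $a_i$ virtually fixes a nonempty finite set $E_i$ of ends. Since $a_{i-1}$ commensurates $\langle a_i\rangle$, it preserves $E_i$, so $E_i\subseteq E_{i-1}$. Going around the cycle, the whole group preserves a finite set of ends, which is impossible.

For commutative couplings, finiteness of $E_i$ comes from the argument of Adams \cite{Ada}: three boundary maps have a barycenter. In general a boundary map is an operator-valued measure, and three such measures need not have a joint distribution. The difficulty is of the same kind as in the Peterson--Thom conjecture. That conjecture was proved for free groups by random matrix methods \cite{Hay,BeC,BoC}, and is formulated for hyperbolic groups in \cite{ACFI}.

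We use an $L^4$-estimate to show that an invariant boundary map has a definite amount of atoms. The set $E_i$ then becomes a projection in a semifinite von Neumann algebra, and this projection has finite trace. The estimate is a form of the Cotlar identity used for free groups by Ozawa \cite{Oza} and by Mei and Ricard \cite{MR}. Our boundary modules are relatives of the boundary realizations of Kuhn and Steger \cite{KS,HKS}. Central states on boundary crossed products were used by Boutonnet and Carderi to study maximal amenability \cite{BCa}.

\subsubsection{From ellipticity to rigidity}

Ellipticity produces a quantum automorphism of the polygonal complex of $G$, that is, a matrix of projections which behaves like a permutation matrix. We show that it is classical. First, the geometry of the complex forces the entries along a polygon to commute. Then a comparison of traces, modelled on Kida's modular cocycle for Baumslag--Solitar groups \cite{Kid2}, shows that generators are sent to generators.

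\paragraph*{Structure of the paper.} Section~\ref{sec:geometry} contains the geometry. Section~\ref{sec:canonical} defines canonical vertex sets in a coupling, and Section~\ref{sec:tree} proves the ellipticity theorem. Theorem~\ref{theo:self} is proved in Section~\ref{sec:self}, and the other results in Section~\ref{sec:rigidity}. Appendix~\ref{sec:appendix} collects the standard facts on traces and modules that we use.

\section{Higman groups and their trees}\label{sec:geometry}

In this section $G=\Hig_\sigma$. We will use that, in the group $\langle a,t\mid ta^mt^{-1}=a^n\rangle$ with $|m|<|n|$,
\begin{equation}\label{eq:BS}
t^Na^{M'}=a^Mt^{N'}\quad\Longrightarrow\quad N=N'\ \text{ and }\ M=(n/m)^NM'.
\end{equation}
This is seen by letting $a$ and $t$ act on $\mathbb R$ by $s\mapsto s+1$ and $s\mapsto ns/m$.

\subsection{The developed complex}

Let $X$ be the polygonal complex of \cite[Section~2]{HH}, studied by Martin \cite{Mar} for $\Hig_4$. Its $2$-cells are $k$-gons, called \emph{polygons}, and are indexed by the elements of $G$. The base polygon is a strict fundamental domain. It has vertices $x_i$, with stabilizer $\langle a_{i-1},a_i\rangle$, and edges $e_i$, with stabilizer $\langle a_i\rangle$, oriented from $x_i$ to $x_{i+1}$. Translates of $x_i$ and $e_i$ have \emph{type} $i$. We write $x\to y$ if there is an edge oriented from $x$ to $y$. We need the following facts.

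\begin{itemize}
\item[(X1)] The complex $X$ is simply connected. The stabilizer of $x_i$ is the Baumslag--Solitar group given by the relation between $a_{i-1}$ and $a_i$. The link of a vertex is a simple bipartite graph, whose parts are the incoming and the outgoing edges \cite[Lemmas~2.1--2.3 and Section~2.2]{HH}.
\item[(X2)] If $e$ is oriented towards $x$, and $e'\ne e$ is incident on $x$, then $G_e\cap G_{e'}=\{1\}$ \cite[Lemma~2.4]{HH}.
\item[(X3)] Let $y_i$, $i\in\Z/k\Z$, be distinct vertices. If, for $i\neq j$, the group $G_{y_i}\cap G_{y_j}$ is nontrivial exactly when $j=i\pm1$, then the $y_i$ are the consecutive vertices of a polygon \cite[Lemma~4.4]{HH}.
\item[(X4)] The groups $G$ and $\widehat{\Hig}_\sigma$ are ICC \cite[Lemmas~2.6 and~2.9]{HH}.
\end{itemize}

Cut each polygon into $k$ unit squares along the \emph{spokes} joining its center to the midpoints of its edges. A spoke has the type of the edge it meets. By (X1) and the link condition, this makes $X$ a $\mathrm{CAT}(0)$ square complex. We always use this metric.

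\begin{lemma}\label{lem:X}
\begin{enumerate}
\item The fixed set of an element $g\ne1$ is empty, a vertex, or a union of edges with a common origin.
\item Two distinct vertices of the same type have at most one common neighbor. A path $x\to y\to z$ lies in at most one polygon.
\item Every directed closed path of length $k$ bounds a polygon.
\end{enumerate}
\end{lemma}

\begin{proof}
The fixed set is a connected subcomplex without $2$-cells, so (X2) gives the first assertion. Two edges of the same type at a vertex form a geodesic, since the link is bipartite. Uniqueness of geodesics and simplicity of links give the second assertion. The vertices of a directed closed path of length $k$ have distinct types. By the first assertion they satisfy the hypothesis of (X3).
\end{proof}

\subsection{The dual trees}

We recall a construction from the proof of \cite[Lemma~6.2]{HH}. A \emph{wall of type $i$} is a connected component of the union of all spokes of types $i-1$ and $i+1$. A \emph{region of type $i$} is the closure of a component of the complement of these walls. Since $k\ge4$, walls and regions are locally convex, hence convex. Each wall is a two-sided tree, and separates $X$ into two components. So the regions and walls of type $i$ are the vertices and edges of a tree $T_i$. The group $G$ acts on $T_i$ with one orbit of edges and two orbits of vertices.

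\begin{lemma}\label{lem:trees}
\begin{enumerate}
\item A nontrivial element which fixes a path of length $3$ in $T_i$ is a hyperbolic isometry of $X$.
\item Every vertex of $T_i$ has infinite valence, and $\partial T_i$ carries no $G$-invariant probability measure.
\item A subgroup $K\subseteq G$ which fixes a vertex in every $T_i$ fixes a vertex of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of $G$ is elliptic or hyperbolic on $X$ \cite[II.6.6]{BH}. Let $g\neq1$ be elliptic. If $g$ preserves a wall of type $i$, it fixes a point of that wall, hence an edge of type $i\pm1$ crossing it. By Lemma~\ref{lem:X}(1), all such walls bound the region containing the common origin of these edges. This proves (1).

It also shows that no nontrivial power of $a_i$ or $a_{i+2}$ preserves a wall of type $i$. Each of the two regions meeting the base polygon is preserved by one of these two generators, so valences are infinite. The stabilizer of a vertex of $T_i$ is transitive on the incident edges. An invariant measure would therefore give equal mass to the members of an infinite partition of $\partial T_i$. This proves (2).

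For (3), let $C\subseteq X$ be nonempty, convex and $K$-invariant. The regions of type $i$ which meet $C$ span a $K$-invariant subtree of $T_i$. As $K$ fixes a vertex of $T_i$, it fixes one in this subtree, and we may intersect $C$ with the corresponding region. Starting from $X$ and doing this for each $i$, we get a nonempty convex $K$-invariant set $C$ which lies in a region of every type.

In the quotient polygon, the image of $C$ lies, for each $i$, in one of the two closed pieces cut out by the spokes of types $i\pm1$. Let $I$ be the set of types of the spokes contained in all these pieces. If $i\in I$, then $I\subseteq\{i-1,i,i+1\}$. As $k\ge4$, the set $I$ is contained in a pair of consecutive types. So the image of $C$ lies in a single square. Each component of the preimage of that square is the union of the squares at one vertex of $X$, and is bounded. Thus $K$ fixes a point of $X$, hence a vertex.
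\end{proof}

\subsection{Thick subtrees}

\begin{de}\label{de:centered}
Let a group act on a countable tree $T$. A nonempty subtree is \emph{thick} if each of its finite subtrees has nontrivial pointwise stabilizer. The action is \emph{centered} if there are an invariant Borel set $D\subseteq\partial T$ and an equivariant Borel map
\[\kappa:\{\text{thick subtrees}\}\to T^{(0)}\sqcup D\]
such that, for every thick subtree $Y$, any end of $Y$ which lies in $D$ is equal to $\kappa(Y)$.
\end{de}

Here a subtree is identified with its vertex set, which is a point of the compact space $2^{T^{(0)}}$.

\begin{prop}\label{prop:centered}
Under assumption \eqref{hyp}, the action of $G$ on each $T_i$ is centered.
\end{prop}

The argument for $k=4$ rests on the growth of exponents in flat parts of $X$, which also underlies Martin's study of flats in \cite{Mar}.

\begin{proof}
For a bounded thick subtree $Y$, let $\kappa(Y)$ be its circumcenter. If this is the midpoint of an edge, take instead the endpoint in a prescribed orbit.

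Suppose that $k\ge5$, and that $g\neq1$ fixes three consecutive edges $W_1,W_2,W_3$ of $T_i$. By Lemma~\ref{lem:trees}(1), it has axes in the walls $W_1$ and $W_3$. These bound a flat strip. The wall $W_2$ meets the interior of the strip in a convex $g$-invariant set, which contains a line, hence the center of a polygon. This is impossible, because the cone angle at a center is $k\pi/2>2\pi$. So thick subtrees are bounded, and we take $D=\emptyset$.

From now on $k=4$. Polygons are then Euclidean squares, and the \emph{carrier} of a wall $W$, which is the union of the polygons it crosses, is a convex subcomplex $W\times[-1,1]$.

\smallskip\noindent\emph{Labels.}
Two distinct polygons sharing an edge of type $j$ have the form $h$ and $ha_j^N$. We call $N$ the \emph{label} of the crossing from the first to the second, and $|N|$ its \emph{weight}. Consider four polygons forming a $2\times2$ grid around a vertex of type $j+1$. With $t=a_j$ and $a=a_{j+1}$, they are $h$, $ht^N$, $ha^M$ and $ht^Na^{M'}=ha^Mt^{N'}$. The two incoming edges form one line of the grid, and the two outgoing edges form the other. Cross each line in a fixed direction. By \eqref{eq:BS} and the inequality $n_j/m_j>1$:
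\begin{itemize}
\item[(a)] the incoming edges have the same label $N$, and the outgoing edges have labels of the same sign;
\item[(b)] if $N>0$, the outgoing edge on the side from which we cross is strictly heavier than the three other edges.
\end{itemize}
For (b), note that $M$ is divisible by the $N$-th power of the reduced numerator of $n_j/m_j$, so $|M|\ge2^N>N$.

For distinct walls $W,W'$ of type $i$, write $W>W'$ if some crossing from a polygon of the carrier of $W$ to a polygon of the carrier of $W'$ has positive label. The intersection of the carriers is a connected graph, so by (a) all such crossings have the same sign. Let $D$ be the set of ends of $T_i$ represented by a ray whose edges satisfy $W_1>W_2>\cdots$. It is Borel and invariant.

\smallskip\noindent\emph{Comparing the edges of an unbounded thick subtree $Y$.}
Every finite subtree of $Y$ is fixed by a hyperbolic isometry $g$ of $X$, by Lemma~\ref{lem:trees}(1). The edges of $X$ contained in a region form a tree. If $g$ preserves the region, it has a unique axis in this tree. This axis lies in the carrier of each $g$-invariant wall bounding the region. Hence any two adjacent edges of $Y$ are comparable.

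We claim that $Y$ contains no path $W_1,W_2,W_3$ with $W_1<W_2>W_3$. Otherwise we get three consecutive $g$-invariant rows of polygons, one in each carrier. The middle row is bounded by two axes $L,L'$, and we call its other edges \emph{rungs}. The rungs and the edges of $L\cup L'$ receive $g$-periodic weights. By (b) and our assumption, each rung is heavier than the edges of $L\cup L'$ arriving at its origin. At the terminal vertex of a rung, one of the two outgoing edges is heavier than the other and than the rung. Say that the rung \emph{leans} to that side.

If two consecutive rungs leaned towards each other, weights would increase strictly all the way around the directed boundary of the polygon between them. So by periodicity all rungs lean to the same side. By (a), the weights along $L$ are then monotone and nonconstant. This contradicts periodicity and proves the claim.

\smallskip\noindent\emph{Definition of $\kappa(Y)$.}
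Say that an edge $W$ of $Y$ \emph{points to} its endpoint $v$ if $W>W'$ for some edge $W'$ of $Y$ at $v$. By comparability, at most one edge of $Y$ at $v$ does not point to $v$. If it exists, call it the \emph{exit} of $v$. By the claim, every edge is the exit of at least one of its endpoints. Therefore the paths obtained by following exits from any two vertices eventually merge.

These paths stop at a vertex, oscillate along an edge, or converge to an end, which then lies in $D$. Accordingly, let $\kappa(Y)$ be this vertex, the endpoint of this edge in a prescribed orbit, or this end. A decreasing ray in $Y$ follows exits, so any end of $Y$ in $D$ equals $\kappa(Y)$. The map $\kappa$ is equivariant, and it is Borel because its definition only involves quantifiers over countable sets.
\end{proof}

\section{Canonical vertex sets in a coupling}\label{sec:canonical}

Let $\cM$ be a coupling between countable groups $G$ and $H$. Replacing $\cM$ by the subalgebra generated by all translates of two fundamental domains, we may and will assume that couplings have separable predual. Fix a fundamental domain $p$ for $G$, and normalize $\Tr(p)=1$. For any fundamental domain $q$ for $G$, write $q_g=g(q)$. By Lemma~\ref{lem:trace}, the fixed-point algebra $Q=\cM^G$ has the faithful normal tracial state $\tau=\Tr(p\,\cdot\,)$.

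The next definition expresses Popa's intertwining-by-bimodules \cite{Pop} in terms of couplings.

\begin{de}
Let $K\subseteq G$ and $A\subseteq H$ be subgroups. An element $y\in\cM_+$ is \emph{$(K,A)$-summable} if it is $(K\times A)$-invariant and $\sum_{g\in G/K}g(y)$ is bounded. We denote by $z_A(K)$ the supremum of the supports of these elements.
\end{de}

\begin{lemma}\label{lem:z}
\begin{enumerate}
\item One has $(g,h)z_A(K)=z_{hAh^{-1}}(gKg^{-1})$. The projection $z_A(K)$ increases with $K$, and depends only on the commensurability class of $A$.
\item If $A$ is infinite, then $z_A(\{1\})=0$.
\item Let $L\subseteq K$. If $y'\in\cM_+$ is $(L\times A)$-invariant and $\sum_{g\in K/L}g(y')$ is bounded, then $y'(z_A(K)-z_A(L))=0$.
\item For all subgroups $K,K'$, one has $z_A(K')z_A(K)=z_A(K\cap K')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the equivariance is clear, and the other assertions follow by summing a summable element over cosets. For (2), a $(\{1\},A)$-summable $y$ satisfies $\Tr(y)=\tau(\sum_gg(y))<\infty$. If $p'$ is a fundamental domain for $H$, then $\Tr(y)=\sum_h\Tr(h(p')y)$. The terms are constant on the infinite cosets $Ah$, so $y=0$.

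For (3), write $z=z_A(L)$, and let $y$ be $(K,A)$-summable. Then $yy'y$ is $(L,A)$-summable, so $y'y(1-z)=0$. This applies in particular when $y'$ is replaced by any $(L,A)$-summable element. Hence $zy(1-z)=0$, that is, $y$ commutes with $z$. It follows that $y'(1-z)y=0$ for every such $y$, and so $y'(1-z)z_A(K)=0$. For (4), apply (3) with $L=K\cap K'$ to all $(K',A)$-summable elements $y'$.
\end{proof}

In particular, for fixed $A$, all the projections $z_A(K)$ commute. This lets us extend the canonical vertex sets of \cite[Section~5.4]{HH} to arbitrary couplings.

A \emph{field} on a standard Borel $G$-space is a weakly countably additive map $\Phi$ from its Borel subsets to $\cM_+$ such that $g(\Phi(S))=\Phi(gS)$ for all $g\in G$. Its \emph{mass} is its value on the whole space, and belongs to $Q$. The field is \emph{$A$-invariant} if $A$ fixes its values. Lemma~\ref{lem:z} immediately gives the following.

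\begin{cor}\label{cor:canonical}
Let $I$ be a countable $G$-set and let $A\subseteq H$ be infinite. There is a unique projection-valued field $Z_A$ on $2^I$, of mass $1$, such that $Z_A(\{Y:v\in Y\})=z_A(G_v)$ for all $v\in I$. It is invariant under the commensurator of $A$. For $Z_A$-almost every $Y$ and every nonempty finite $F\subseteq Y$, the pointwise stabilizer of $F$ is nontrivial, and all its fixed points belong to $Y$. \qed
\end{cor}

We say that $A$ is \emph{elliptic} in $I$ if $\sup_{v\in I}z_A(G_v)=1$, that is, if $Y$ is almost surely nonempty. For a complex, this refers to the vertex set.

\section{Ellipticity in trees}\label{sec:tree}

\subsection{Statement}

\begin{theo}\label{theo:tree}
Let $G$ be a countable group with a centered action on a countable tree $T$ without leaves. Assume that $\partial T$ carries no $G$-invariant probability measure. Let $H$ be generated by elements $a_i$ of infinite order, $i\in\Z/k\Z$, such that $a_{i-1}$ commensurates $A_i=\langle a_i\rangle$.

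Then, in every coupling between $G$ and $H$, every $A_i$ is elliptic in $T$.
\end{theo}

\paragraph*{Standing assumptions.} In this section $G,T,H$ are as in the theorem, and $D,\kappa$ are as in Definition~\ref{de:centered}. We also assume that each $h\in H$ acts on $\cM$ by conjugation by a unitary $w_h\in Q$. This is no loss of generality. Indeed $\cM\rtimes H$ is a coupling with this property, where $G$ fixes the canonical unitaries. The conditional expectation onto $\cM$ is faithful, normal and equivariant, so the projections $z_A(K)$ are the same in both couplings.

For an infinite subgroup $A\subseteq H$, put $z_A=\sup_{v\in T^{(0)}}z_A(G_v)$. This is an $A$-invariant projection of $Q$, and we must show that $z_{A_i}=1$. By Corollary~\ref{cor:canonical}, the field $Z_A$ is concentrated on the empty set and the thick subtrees. Pushing it forward by $\kappa$ gives a projection-valued field $\Xi_A$ on $T^{(0)}\sqcup D$, of mass $z_A$, which is invariant under the commensurator of $A$.

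\subsection{An $L^4$-estimate}

For an oriented edge $e$ of $T$, let $T_e$ be the half-tree into which it points, and let $[e]\subseteq\partial T$ be the set of ends of $T_e$. We call $[e]$ a \emph{shadow}. Two half-trees are disjoint, or nested, or defined by distinct edges which point towards each other. In the last case the two shadows cover $\partial T$. Hence the indicator functions of shadows span an algebra.

Fix a vertex $o$. For $r\ge1$, let $\cP_r$ be the partition of $\partial T$ according to the $r$-th edge of the ray from $o$. Let $\Phi$ be a field on $\partial T$ with mass $x$, and let $q,q'$ be fundamental domains for $G$. Define
\begin{gather*}
c_r(q)=\sum_{S\in\cP_r}\|\Phi(S)q\|_2^2,\qquad
\eps_r(q,q')^2=\sum_{d(o,go)\ge2r}\|q'_g\,x\,q\|_2^2,\\
N_r(q,q')^2=\sum_{g\in G}\ \sum_{S,S'\in\cP_r}\|q'_g\,\Phi(S\cap gS')\,q\|_2^2.
\end{gather*}
We write $c_r$ or $c_r(\Phi)$ for $c_r(p)$. Note that $c_r\le\|x\|\tau(x)$. When $\cM$ is commutative, $c_r$ converges to the expected sum of the squares of the atoms of a random measure.

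\begin{lemma}\label{lem:cotlar}
With $s=c_r(q)^{1/2}+c_r(q')^{1/2}$, one has
\[\eps_r(q,q')\le s+N_r(q,q')\qquad\text{and}\qquad N_r(q,q')^2\le c_r(q)+c_r(q')+(s+\eps_r(q,q'))^2.\]
In particular $N_r(q,q')$ is finite, and $N_r(p,p)^2\le6c_r+o(1)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:sums}
\sum_{g,S}\|q'_g\Phi(S)q\|_2^2=c_r(q),\qquad
\sum_{g,S'}\|q'_g\Phi(gS')q\|_2^2=\sum_{g,S'}\|q'\Phi(S')q_{g^{-1}}\|_2^2=c_r(q').
\end{equation}
Sort the terms of $N_r(q,q')^2$ by the relative position of the half-trees defining $S$ and $gS'$. Disjoint half-trees contribute nothing. Given $g$ and $S$, there is at most one $S'$ with $S\subseteq gS'$, and symmetrically. So nested half-trees contribute at most $c_r(q)+c_r(q')$.

The edges point towards each other exactly when $d(o,go)\ge2r$, $S=S_g$ and $S'=S_{g^{-1}}$, where $S_g$ is the shadow of the $r$-th edge of $[o,go]$. In this case
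\[\Phi(S_g\cap gS_{g^{-1}})+x=\Phi(S_g)+\Phi(gS_{g^{-1}}).\]
Multiply by $q'_g$ on the left and by $q$ on the right, and take the $\ell^2$-norm over these $g$. By \eqref{eq:sums}, the right-hand side has norm at most $s$. Both inequalities follow from the triangle inequality. Finally, $\eps_r(p,p)^2$ is a tail of the convergent series $\sum_g\|p_gxp\|_2^2$.
\end{proof}

\subsection{Boundary modules}

Let $\cR=\cM\rtimes G$, with its canonical trace and unitaries $u_g$, and let $\cR_0$ be the algebraic crossed product. The space $L^2(\cM)$ is a right $\cR$-module, where $\cM$ acts by right multiplication and $\xi\cdot u_g^*=g(\xi)$. The map $p\cdot y\mapsto py$ identifies it with $pL^2(\cR)$. Its endomorphisms are the left multiplications by elements of $Q$.

\begin{de}
A \emph{boundary module} is a separable normal right $\cR$-module $\cK$ with a spectral measure $\pi$ on $\partial T$ which commutes with $\cM$ and satisfies $(\pi(S)\xi)\cdot u_g^*=\pi(gS)(\xi\cdot u_g^*)$. A \emph{module map} is a bounded $\cR$-linear map $V:L^2(\cM)\to\cK$.
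\end{de}

A module map defines a field $\Phi_V(S)=V^*\pi(S)V$ on $\partial T$. We denote by $\cN$ the commutant of $\cR$ on $\cK$, with the trace of Appendix~\ref{sec:appendix}, and by $\cD\subseteq\cN$ the subalgebra commuting with $\pi$. The trace need not be semifinite on $\cD$. Let $E$ be the orthogonal projection of $L^2(\cN)$ onto the closure $L^2(\cD)$ of $\cD\cap L^2(\cN)$. It preserves positivity.

\begin{lemma}\label{lem:dilation}
Every field $\Phi$ on $\partial T$ equals $\Phi_V$ for a module map into a boundary module in which $\pi$ has the same null sets as $\Phi$.
\end{lemma}

\begin{proof}
We use the Naimark dilation. Let $\cK$ be the separated completion of the span of the tensors $1_S\otimes\xi$, with $S$ Borel and $\xi\in L^2(\cM)$, for
\[\langle1_S\otimes\xi,1_{S'}\otimes\xi'\rangle=\langle\Phi(S\cap S')\xi,\xi'\rangle.\]
Let $\pi$ act on the first factor and $\cM$ on the right of the second. Put $(1_S\otimes\xi)\cdot u_g^*=1_{gS}\otimes g(\xi)$ and $V\xi=1\otimes\xi$. It only remains to see that this representation of $\cR_0$ extends normally to $\cR$.

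The representation is generated by the vectors $\zeta=1_S\otimes p$ with $S$ a shadow. For $y=\sum_gu_g^*y_g\in\cR_0$, we have $\langle\zeta,\zeta\cdot y\rangle=\sum_g\Tr(y_g^*\,p_g\Phi(S\cap gS)p)$. By Lemma~\ref{lem:cotlar}, with $r=1$ and a suitable base vertex, the elements $p_g\Phi(S\cap gS)p$ are square-summable. Since $\zeta=\zeta\cdot p$, we get $|\langle\zeta,\zeta\cdot y\rangle|\le C\|pyp\|_2$. So the vector functional of $\zeta$ extends to a normal positive functional on $\cR$, and the cyclic representation it generates is normal.
\end{proof}

The next lemma shows that the numbers $c_r$ detect elements of finite trace in $\cD$.

\begin{lemma}\label{lem:atoms}
Let $V$ be a module map into a boundary module, and let $\Phi=\Phi_V$. Then
\[N_r(q,q')^2\le N_r(q,q)N_r(q',q')\qquad\text{and}\qquad\limsup_{r\to\infty}c_r\le6\,\|E(VV^*)\|_2^2.\]
\end{lemma}

\begin{proof}
Put $\zeta_S=\pi(S)Vq$ and $\Theta_r(q)=\sum_{S\in\cP_r}\zeta_S\zeta_S^*\in L^1(\cN)_+$. For $\eta\in\cK$, testing against $\zeta_S\cdot\sum_gu_g^*y_g=\sum_g\pi(gS)V(q_gy_g)$ gives $\|\zeta_S^*\eta\|_2^2=\sum_g\|q_gV^*\pi(gS)\eta\|_2^2$. By \eqref{eq:module},
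\begin{equation}\label{eq:theta}
\Tr(\Theta_r(q)\,\eta\eta^*)=\sum_{g\in G}\sum_{S\in\cP_r}\|q_gV^*\pi(gS)\eta\|_2^2.
\end{equation}
Hence $\Tr(\Theta_r(q')\Theta_r(q))=N_r(q,q')^2$. The first inequality is therefore the Cauchy--Schwarz inequality in $L^2(\cN)$.

Let $c=\limsup c_r$ and $\Theta_r=\Theta_r(p)$. By Lemma~\ref{lem:cotlar}, along a subsequence we have $c_r\to c$ and $\Theta_r\to\Theta$ weakly in $L^2(\cN)$, with $\Theta\ge0$ and $\|\Theta\|_2^2\le6c$. Since $VV^*=(Vp)(Vp)^*$, equations \eqref{eq:theta} and \eqref{eq:sums} give $\Tr(\Theta_rVV^*)=c_r$. If $\Theta\in L^2(\cD)$, we conclude that
\[c=\Tr(\Theta\,E(VV^*))\le(6c)^{1/2}\|E(VV^*)\|_2,\]
as desired. So it remains to show that $\Theta$ commutes with $\pi$.

Let $\cK_0$ be the span of the vectors $(\pi(S)Vp)\cdot y$, with $S$ a shadow and $y\in\cR_0$. It is invariant under $\cR_0$ and under $\pi(S)$ for every shadow $S$. The projection onto its closure lies in $\cD$, so we may assume that $\cK_0$ is dense. By Lemma~\ref{lem:cotlar}, the vectors of $\cK_0$ lie in $L^4$, so that $\eta\eta'^*\in L^2(\cN)$ for $\eta,\eta'\in\cK_0$.

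Fix an oriented edge $e$, with opposite $\bar e$. Let $\eta\in\pi([e])\cK_0$ and $\eta'\in\pi([\bar e])\cK_0$. Polarizing \eqref{eq:theta} gives
\[\Tr(\Theta_r\,\eta\eta'^*)=\sum_{g,S}\big\langle p_gV^*\pi(gS)\eta,\ p_gV^*\pi(gS)\eta'\big\rangle.\]
A term vanishes unless $gS$ meets both $[e]$ and $[\bar e]$. In that case $e$ lies in the half-tree defining $gS$. So $d(go,e)\ge r$, and $gS$ contains $[e]$ or $[\bar e]$. For each $g$, at most one $S$ satisfies $gS\supseteq[e]$, and then $\pi(gS)\eta=\eta$. By the Cauchy--Schwarz inequality, these terms contribute at most
\[\Big(\sum_{d(go,e)\ge r}\|p_gV^*\eta\|_2^2\Big)^{1/2}\ \Tr(\Theta_r\,\eta'\eta'^*)^{1/2}.\]
The first factor tends to $0$ and the second is bounded. The terms with $gS\supseteq[\bar e]$ are symmetric. Therefore $\langle\Theta^{1/2}\eta,\Theta^{1/2}\eta'\rangle=\Tr(\Theta\,\eta\eta'^*)=0$.

Thus the unitary $\pi([e])-\pi([\bar e])$ preserves the quadratic form of $\Theta$ on $\cK_0$. By Lemma~\ref{lem:core}, $\cK_0$ is a core for $\Theta^{1/2}$, so this unitary commutes with $\Theta$. Shadows generate the Borel $\sigma$-algebra, and the proof is complete.
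\end{proof}

\subsection{Invariant fields have large atoms}

In this subsection $A=\langle a\rangle\subseteq H$ is infinite cyclic. We first consider its non-elliptic part.

\begin{lemma}\label{lem:existence}
There is an $A$-invariant field on $\partial T$ with mass $1-z_A$.
\end{lemma}

\begin{proof}
Put $y=1-z_A$ and fix a free ultrafilter $\omega$ on $\mathbb N$. For $Y\subseteq T^{(0)}$, define the weak limit
\[\Psi(Y)=\lim_{N\to\omega}\frac1N\sum_{n=1}^N\ \sum_{go\in Y}y\,a^n(p_g)\,y.\]
This is finitely additive, $G$-equivariant and $A$-invariant, with total mass $y$. For a vertex $v$, let $\Delta(v)=y-\sum_e\Psi(T_e)\ge0$, where $e$ runs over the oriented edges issuing from $v$. If $F$ is a finite subtree containing $v$, then $\Delta(v)$ is at most the $\Psi$-mass of the set of vertices whose projection to $F$ is $v$. Hence $\sum_v\Delta(v)\le y$. So $\Delta(v)$ is $(G_v,A)$-summable. It is supported under both $z_A$ and $y$, and therefore vanishes.

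It follows that $\Psi(T_e)$ is the sum of the $\Psi(T_{e'})$ over the edges $e'\neq\bar e$ which follow $e$. By Kolmogorov's extension theorem, there is a field with $\Phi([e])=\Psi(T_e)$ for all $e$.
\end{proof}

\begin{lemma}\label{lem:nonelliptic}
Let $\Phi$ be an $A$-invariant field on $\partial T$ whose mass $x$ satisfies $xz_A=0$. Then $\tau(x^2)\le20\liminf_rc_r(\Phi)$.
\end{lemma}

\begin{proof}
Fix $R\geq 0$, and let $B=\sum_{d(o,go)\le R}p_g$. We claim that $\|a^n(B)xp\|_2^2\to0$ in Ces\`aro mean. Fix $s>R$. Since $xp=\sum_{S\in\cP_s}\Phi(S)p$ in $L^2(\cM)$, it suffices to prove the claim with $\Phi([e])p$ in place of $xp$, where $e$ is the $s$-th edge of a ray from $o$.

If $d(o,go)\le R$, then $e'=g^{-1}e$ is the $j$-th edge of a ray from $o$ for some $j\le s+R$. So $B\le\sum_{e'}B_{e'}$, where $e'$ runs over these edges and $B_{e'}=\sum_{ge'=e}p_g$. We have
\[\|a^n(B_{e'})\Phi([e])p\|_2^2=\sum_{ge'=e}\|a^n(p)\Phi([e'])p_{g^{-1}}\|_2^2\le\|p\,\Phi([e'])\|_2^2,\]
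and the sum of the right-hand side over $e'$ is at most $c_1+\dots+c_{s+R}$. By dominated convergence, it suffices to treat one $e'$. Every weak cluster point of the Ces\`aro means of $a^n(B_{e'})$ is $(G_e,A)$-summable, hence supported under $z_A$. As $z_A\Phi([e])=0$, the claim follows.

By the claim, $\sup_n\eps_r(p,a^n(p))=\|xp\|_2=\tau(x^2)^{1/2}$ for every $r$. For $q=a^n(p)$, invariance of $\Phi$ gives $c_r(q)=c_r$ and $N_r(q,q)=N_r(p,p)$. So $N_r(p,q)\le N_r(p,p)$ by Lemmas~\ref{lem:dilation} and~\ref{lem:atoms}. Lemma~\ref{lem:cotlar} now yields
\[\tau(x^2)^{1/2}\le2c_r^{1/2}+(6c_r+o(1))^{1/2},\]
and $(2+\sqrt6)^2<20$.
\end{proof}

The elliptic part is controlled by the canonical vertex set. The next lemma is needed only when $D\neq\emptyset$.

\begin{lemma}\label{lem:elliptic}
Let $\Phi$ be an $A$-invariant field on $\partial T$, concentrated on $D$, whose mass $x$ satisfies $xz_A=x$. Then $c_r(\Phi)=\tau(x^2)$ for every $r$.
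\end{lemma}

\begin{proof}
Let $v\ne v'$ be vertices, and let $e$ be the last edge of the path from $v$ to $v'$. The translates of $[e]$ indexed by $G_v/(G_v\cap G_{v'})$ are disjoint. So Lemma~\ref{lem:z}(3) gives
\[\Phi([e])\,Z_A(\{Y:v\in Y,\ v'\notin Y\})=0.\]
The corresponding rectangles in $\partial T\times2^{T^{(0)}}$ are open. They cover all pairs $(\xi,Y)$ where $Y$ is a nonempty subtree and $\xi$ is not an end of $Y$. It follows that $\Phi(S)Z_A(\cY)=0$ for every Borel rectangle $S\times\cY$ made of such pairs. Indeed, by inner regularity we may assume that $S$ and $\cY$ are compact, and then $S\times\cY$ splits into finitely many subrectangles of the above ones.

For a Borel set $S\subseteq D$, we can take $\cY=\{Y\text{ thick}:\kappa(Y)\notin S\}$. This gives $\Phi(S)=\Phi(S)\Xi_A(S)$. The same holds for $D\setminus S$, so $\Phi(S)=x\,\Xi_A(S)$. Taking adjoints, $x$ commutes with $\Xi_A(S)$, and $\Phi(S)^2=x\Phi(S)$. Hence $\sum_{S\in\cP_r}\Phi(S)^2=x^2$.
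\end{proof}

\begin{cor}\label{cor:atoms}
Let $V$ be a module map such that $\Phi_V$ is $A$-invariant. Assume that $\Phi_V$ is concentrated on $D$, or that $Vz_A=0$. Then $\tau(V^*V)^2\le240\,\|E(VV^*)\|_2^2$.
\end{cor}

\begin{proof}
Put $V_1=Vz_A$ and $V_2=V(1-z_A)$. Their fields satisfy the hypotheses of Lemmas~\ref{lem:elliptic} and~\ref{lem:nonelliptic} respectively. With Lemma~\ref{lem:atoms}, we get $\tau(V_j^*V_j)^2\le120\|E(V_jV_j^*)\|_2^2$. Now $\tau(V^*V)$ is the sum of the two numbers $\tau(V_j^*V_j)$, and $E(VV^*)$ is the sum of the two positive elements $E(V_jV_j^*)$.
\end{proof}

\subsection{Conclusion}

We can now go around the cycle.

\begin{prop}\label{prop:cycle}
Let $\Phi$ be a field on $\partial T$ which is $A_j$-invariant for some $j$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\Phi$ is concentrated on $D$;
\item[(b)] $\Phi$ takes values in $y\cM y$, where $y\in Q$ is an $H$-invariant projection orthogonal to every $z_{A_i}$.
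\end{itemize}
Then $\Phi=0$.
\end{prop}

\begin{proof}
In case (a), put $y=1$. Suppose that $\Phi\ne0$. Observe that two module maps $V,V'$ into the same boundary module define the same field if and only if
\begin{equation}\label{eq:equiv}
V'=vV\quad\text{for a partial isometry }v\in\cD\text{ with }v^*vV=V.
\end{equation}
Indeed, one defines $v$ by $\pi(S)V\xi\mapsto\pi(S)V'\xi$. Moreover $\Phi_{Vb}=b^*\Phi_Vb$ for $b\in Q$.

\smallskip\noindent\emph{Step 1: passing to the atomic part.}
Write $\Phi=\Phi_V$ as in Lemma~\ref{lem:dilation}. Let $e$ be the supremum of the finite-trace projections of $\cD$, which is central in $\cD$. By Corollary~\ref{cor:atoms}, $E(VV^*)\neq0$, so $V_0=eV$ is nonzero. By \eqref{eq:equiv} and centrality of $e$, the field $\Phi_{V_0}$ is still $A_j$-invariant. Also $V_0=V_0y$. Replace $\cK$ by $e\cK\otimes\ell^2(\mathbb N)$, and view $V_0$ as a map into its first summand. The trace is now semifinite on $\cD$, and in case (a) we have $\pi(D)=1$.

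\smallskip\noindent\emph{Step 2: an algebra of ends.}
Let $\cE$ be the completion of the space of module maps for $\|V\|^2=\tau(V^*V)$. Through $V\mapsto Vp$, it is the subspace $\cK\cdot p$ of $\cK$. Composition makes it a $\cD$-$Q$-bimodule. Let $\cB$ be the commutant of $\cD$ on $\cE$, acting on the right, with the trace of Appendix~\ref{sec:appendix}. We use the same letter for an element of $Q$ and its image in $\cB$.

For $V\in\cE$, let $b_V\in L^1(\cB)_+$ be the density of the vector functional of $V$ on $\cB$. If $V$ is a module map, the density of its vector functional on $\cD$ is $E(VV^*)$. So $\|b_V\|_2=\|E(VV^*)\|_2$ by \eqref{eq:module}. Also, $b_V=b_{V'}$ if and only if \eqref{eq:equiv} holds. Hence $\Phi_V$ is $h$-invariant if and only if $b_V$ commutes with $w_h$.

Let $f\le y$ be a projection of $\cB$ of finite trace. Since $\cK$ has infinite multiplicity, $f=b_V$ for some $V\in\cE$. Let $x\in L^1(Q)$ be the density of $\Tr(f\,\cdot\,)|_Q$, let $r_n=1_{(0,n]}(x)\le y$, and put $V_n=Vr_n$. Then $V_n$ is a module map, with $V_n^*V_n=xr_n$ and $b_{V_n}=r_nfr_n$. Thus
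\begin{equation}\label{eq:trunc}
\tau(V_n^*V_n)\to\Tr(f)\qquad\text{and}\qquad\|b_{V_n}\|_2^2\le\Tr(f).
\end{equation}
If $w_h$ commutes with $f$, it commutes with $x$, so $\Phi_{V_n}$ is $h$-invariant. In particular, if $f$ commutes with some $w_{a_i}$, then Corollary~\ref{cor:atoms} applies to $V_n$, and \eqref{eq:trunc} gives $\Tr(f)\le240$.

\smallskip\noindent\emph{Step 3: the cycle.}
The finite-trace projections $f\le y$ of $\cB$ which commute with $w_{a_i}$ form an upward directed set. By Step 2, their supremum $s_i$ has finite trace. Any finite-trace projection under $y$ which commutes with a nontrivial power of $w_{a_i}$ lies under $s_i$, as one sees by taking the supremum of its finitely many conjugates. Since $a_{i-1}$ commensurates $A_i$, this applies to the conjugates of $s_i$ by $w_{a_{i-1}}^{\pm1}$. Hence $s_i$ commutes with $w_{a_{i-1}}$, and therefore $s_i\le s_{i-1}$.

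All the $s_i$ are thus equal to a single projection $s$, which commutes with every $w_h$. It is nonzero, because it dominates the spectral projections $1_{(\eps,\infty)}(b_{V_0})$. Applying Step 2 to $f=s$, we obtain a nonzero $H$-invariant field $\Phi'$ on $\partial T$. By Lemma~\ref{lem:trace}, $\cM^H$ has a faithful normal $G$-invariant finite trace $\Tr_H$. Then $\Tr_H\circ\Phi'$ is a nonzero finite $G$-invariant measure on $\partial T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:tree}]
By Proposition~\ref{prop:cycle}(a), $\Xi_{A_i}(D)=0$. So $z_{A_i}$ is the sum of the projections $\Xi_{A_i}(\{v\})$ over $v\in T^{(0)}$. Each of these is invariant under $a_{i-1}$, hence $(G_v,A_{i-1})$-summable. Thus $z_{A_i}\le z_{A_{i-1}}$ for all $i$. So $y=1-z_{A_i}$ does not depend on $i$, and is $H$-invariant. Lemma~\ref{lem:existence} and Proposition~\ref{prop:cycle}(b) show that $y=0$.
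\end{proof}

\section{Self-couplings of the generalized Higman groups}\label{sec:self}

In this section $G=\Hig_\sigma$ satisfies \eqref{hyp}, $H$ is a second copy of $G$, and $\cM$ is a coupling between $G$ and $H$. Both groups act on $X$. Primed letters denote vertices acted upon by $H$.

\subsection{A quantum automorphism of the complex}

\begin{prop}\label{prop:magic}
There are projections $P(x,x')\in\cM$, for $x,x'\in X^{(0)}$, such that:
\begin{enumerate}
\item $(g,h)P(x,x')=P(gx,hx')$;
\item $\sum_xP(x,x')=1$ and $\sum_{x'}P(x,x')=1$;
\item $P(x,x')P(y,y')=0$ whenever exactly one of $x\to y$ and $x'\to y'$ holds.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $x'$, and let $A\subseteq H$ be the stabilizer of an edge with origin $x'$. It is conjugate to some $\langle a_i\rangle$, and its commensurability class depends only on $x'$. By Lemma~\ref{lem:trees}(2), Proposition~\ref{prop:centered} and Theorem~\ref{theo:tree}, it is elliptic in every $T_j$. By Lemma~\ref{lem:z}(4), the projections $z_A(G_{v_1}\cap\dots\cap G_{v_k})$, with $v_j\in T_j^{(0)}$, have supremum $1$. So $A$ is elliptic in $X$, by Lemma~\ref{lem:trees}(3).

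Consider the field $Z_A$ on $2^{X^{(0)}}$. For almost every $Y$, there is a unique $x\in Y$ such that $x\to y$ for all other $y\in Y$. This is clear if $Y$ is a point. Otherwise Corollary~\ref{cor:canonical} shows that $Y$ contains the endpoints of an edge $x\to y$. It also shows that any further vertex of $Y$ is fixed, together with this edge, by a nontrivial element, and Lemma~\ref{lem:X}(1) applies. Let $P(x,x')$ be the $Z_A$-measure of the set of those $Y$ whose distinguished vertex is $x$. Then (1) and the first half of (2) hold.

Exchanging the roles of $G$ and $H$, we get equivariant projections $P'(x,x')$ with $\sum_{x'}P'(x,x')=1$. Using the trace of Lemma~\ref{lem:trace},
\[\sum_{y'}\Tr_{G_x}\big(P(x,x')P'(x,y')\big)=\Tr_{G_x}(P(x,x'))=\tau\Big(\sum_{g\in G/G_x}P(gx,x')\Big)\le1.\]
The terms on the left are constant on the $H_{x'}$-orbits. For $y'\neq x'$ the orbit is infinite, since $H_{x'}\cap H_{y'}$ fixes an edge at $x'$. So $P(x,x')P'(x,y')=0$ for $y'\neq x'$, which means that $P(x,x')\le P'(x,x')$. By symmetry $P=P'$, and (2) holds.

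Finally, let $x'\to y'$, and take for $A$ the stabilizer of this edge. The projection $P(y,y')$ is $(G_y,A)$-summable. Hence
\[P(y,y')\le z_A(G_y)\le P(y,x')+\sum_{x\to y}P(x,x').\]
By (2), it is orthogonal to $P(y,x')$. This proves one case of (3), and the other is symmetric.
\end{proof}

\subsection{Polygons are sent to polygons}

For $\rho\in\Z/k\Z$, $g\in G$ and $h\in H$, define
\[\Pi_\rho(g,h)=\bigwedge_{i\in\Z/k\Z}P(gx_{i+\rho},hx_i).\]
The first step of the next proof is an argument of Schmidt for quantum automorphisms of graphs without quadrangles \cite{Sch}.

\begin{lemma}\label{lem:polygons}
For every $h$, one has $\sum_{\rho,g}\Pi_\rho(g,h)=1$, and for every $g$, one has $\sum_{\rho,h}\Pi_\rho(g,h)=1$. Moreover, with $j=i+\rho$,
\begin{equation}\label{eq:edge}
\sum_{n\in\Z}\Pi_\rho(ga_j^n,h)=P(gx_j,hx_i)\,P(gx_{j+1},hx_{i+1})=\sum_{n\in\Z}\Pi_\rho(g,ha_i^n).
\end{equation}
\end{lemma}

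\begin{proof}
Fix $h$, and write $P_i(y)=P(y,hx_i)$. For $y\neq\tilde y$, the product $P_i(y)P_{i+1}(z)P_i(\tilde y)$ vanishes unless $y\to z$ and $\tilde y\to z$. By Lemma~\ref{lem:X}(2), this happens for at most one $z$. The sum of these products over $z$ is zero, so they all vanish. Hence the projections $P_i(\cdot)$ commute with the projections $P_{i+1}(\cdot)$.

Suppose that $b=P_0(y_0)P_2(y_2)$ is nonzero. Expand it in two ways:
\[b=\sum_{y_1}P_0(y_0)P_1(y_1)P_2(y_2)=\sum_{y_3,\dots,y_{k-1}}P_0(y_0)P_{k-1}(y_{k-1})\cdots P_3(y_3)P_2(y_2).\]
A nonzero term from each sum gives a directed closed path $(y_i)$, which bounds a polygon by Lemma~\ref{lem:X}(3). By Lemma~\ref{lem:X}(2), the pair $(y_0,y_2)$ determines $y_1$, and then the polygon. So each sum has exactly one nonzero term. Using the commutation already proved, we get
\begin{equation}\label{eq:b}
b=bP_1(y_1)=bP_3(y_3).
\end{equation}
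Let $\tilde b=P_0(\tilde y_0)P_2(y_2)$ be another nonzero product. If $b\tilde b^*\neq0$, then by \eqref{eq:b} the two polygons share the path $y_1\to y_2\to y_3$, and so $\tilde y_0=y_0$. Thus $P_0(\cdot)$ commutes with $P_2(\cdot)$.

The nonzero products $b$ are therefore projections with sum $1$. By \eqref{eq:b}, $b\le P_1(y_1)P_3(y_3)$. Shifting the indices and repeating, we find $b\le P_i(y_i)$ for all $i$, so that $b=\bigwedge_iP_i(y_i)$. This proves the first assertion and the first equality in \eqref{eq:edge}. The others are symmetric.
\end{proof}

\subsection{Generators are sent to generators}

\begin{lemma}\label{lem:modular}
For all $i$ and $\rho$, one has $\Pi_\rho(a_{i+\rho},a_i)=\Pi_\rho(1,1)$.
\end{lemma}

\begin{proof}
We may assume that $f_0=\Pi_\rho(1,1)$ is nonzero. Put $j=i+\rho$ and $\lambda_l=|n_l/m_l|>1$. For $u,u'\in\Z$, let $f_1=\Pi_\rho(a_j^u,a_i^{u'})$. We claim that
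\begin{equation}\label{eq:modular}
f_0f_1\neq0\quad\Longrightarrow\quad\lambda_j^u=\lambda_i^{u'}.
\end{equation}
Let $K_0=\langle a_{j+1}\rangle\subseteq G$ and $L_0=\langle a_{i+1}\rangle\subseteq H$. Put $K_1=a_j^uK_0a_j^{-u}$, $L_1=a_i^{u'}L_0a_i^{-u'}$, $K=K_0\cap K_1$ and $L=L_0\cap L_1$. For $\nu\in\{0,1\}$, equation \eqref{eq:edge} shows that the $K_\nu$-translates of $f_\nu$ and its $L_\nu$-translates add up to the same projection $E_\nu$. The element $b_\nu=E_\nu E_{1-\nu}E_\nu$ is $(K\times L)$-invariant. Summing first over one variable or over the other, Lemma~\ref{lem:trace} gives
\[[L_\nu:L]\,\Tr_K(b_\nu)=\sum_{g\in K_\nu/K,\ h\in L_\nu/L}\Tr\big((g,h)(f_\nu)\,b_\nu\big)=[K_\nu:K]\,\Tr_L(b_\nu).\]
These numbers are finite, and they are nonzero if $f_0f_1\ne0$. Since $\Tr_K$ and $\Tr_L$ are traces, each takes the same value on $b_0$ and $b_1$. Hence
\[\frac{[K_0:K]}{[K_1:K]}=\frac{[L_0:L]}{[L_1:L]}.\]
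By \eqref{eq:BS}, the two sides are $\lambda_j^u$ and $\lambda_i^{u'}$. This proves \eqref{eq:modular}.

Since $a_i$ fixes $x_i$ and $x_{i+1}$, equation \eqref{eq:edge} gives $f_0\le\sum_u\Pi_\rho(a_j^u,a_i)$. By \eqref{eq:modular}, $\lambda_i$ is a positive integral power of $\lambda_j$. By symmetry $\lambda_i=\lambda_j$. So only the term $u=1$ meets $f_0$, and $f_0\le\Pi_\rho(a_j,a_i)$. These two projections have the same finite trace, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:self}]
Suppose that $\Pi_\rho(1,1)\ne0$. Its stabilizer in $G\times H$ contains all the pairs $(a_{i+\rho},a_i)$ by Lemma~\ref{lem:modular}, and meets each factor trivially by Lemma~\ref{lem:polygons}. It is therefore the graph of an automorphism, and $\rho\in F_\sigma$. For $g\in G$ and $\rho\in F_\sigma$, put $\Pi(g\rho)=\Pi_\rho(g,1)$. These projections have sum $1$, and
\[(g_1,h)\Pi(g\rho)=\Pi_\rho(g_1g,h)=\Pi_\rho(g_1g\rho(h)^{-1},1)=\Pi(g_1g\rho h^{-1}).\qedhere\]
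\end{proof}

\section{Superrigidity}\label{sec:rigidity}

We keep $G=\Hig_\sigma$ satisfying \eqref{hyp}, and write $\hat G=\widehat{\Hig}_\sigma$.

\subsection{Von Neumann equivalence}

Let $\cM$ be a coupling between $G$ and $\Lambda$, and let $\theta:\Lambda\to\hat G$ be a homomorphism. A \emph{$\theta$-partition} is a family $(f_\gamma)_{\gamma\in\hat G}$ of positive elements of $\cM$, with sum $1$, such that $(g,\lambda)f_\gamma=f_{g\gamma\theta(\lambda)^{-1}}$. Its members have finite trace, because $\Tr(f_\gamma)=\Tr(p\sum_gf_{g\gamma})\le\Tr(p)$.

\begin{lemma}\label{lem:unique}
Assume that $\theta(\Lambda)$ has finite index in $\hat G$. If there is a $\theta$-partition made of projections, then it is the only $\theta$-partition.
\end{lemma}

\begin{proof}
Let $(f_\gamma)$ be made of projections, and let $(f'_\gamma)$ be any $\theta$-partition. The function $\gamma'\mapsto\Tr(f_\gamma f'_{\gamma'})$ is summable, and invariant under the stabilizer of $\gamma$ in $G\times\Lambda$. This stabilizer acts by conjugating $\gamma^{-1}\gamma'$ by $\theta(\Lambda)\cap G$. By (X4), every $\gamma'\ne\gamma$ has infinite orbit. So $f_\gamma f'_{\gamma'}=0$ for $\gamma'\neq\gamma$, and $f'_\gamma=f_\gamma f'_\gamma=f_\gamma$.
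\end{proof}

Theorem~\ref{theo:vNE} is contained in the following statement. Its proof follows Furman's construction \cite{Fur}, in the form given in \cite{BFS}. The additional point is to find a commutative subalgebra on which that construction can be carried out.

\begin{theo}\label{theo:partition}
For every coupling $\cM$ between $G$ and a countable group $\Lambda$, there are a homomorphism $\theta:\Lambda\to\hat G$, with finite kernel and finite-index image, and a $\theta$-partition made of projections.
\end{theo}

\begin{proof}
Let $p$ and $q$ be fundamental domains for $G$ and $\Lambda$. On a tensor power of $\cM$, let $\Lambda$ act diagonally, and let $G_l$ be the copy of $G$ acting on the $l$-th factor. Put
\[\cM_2=(\cM\ovt\cM)^\Lambda,\qquad\cM_3=(\cM\ovt\cM\ovt\cM)^{G_2\times\Lambda}.\]
The groups $G_1\times\Lambda$ and $G_1\times G_2\times\Lambda$ have the finite-trace fundamental domains $p\otimes q$ and $p\otimes p\otimes q$, and similarly with the factors reversed. By Lemma~\ref{lem:trace}, $\cM_2$ is a coupling between $G_1$ and $G_2$, and $\cM_3$ is a coupling between $G_1$ and $G_3$.

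Let $\Pi(\gamma)\in\cM_2$ be given by Theorem~\ref{theo:self}, and write $\Pi_{12},\Pi_{23},\Pi_{13}$ for its copies in the triple tensor product. Both sides of
\begin{equation}\label{eq:cocycle}
\Pi_{13}(\gamma)=\sum_{\beta\in\hat G}\Pi_{12}(\beta)\,\Pi_{23}(\beta^{-1}\gamma)\,\Pi_{12}(\beta)
\end{equation}
are partitions in $\cM_3$ for the inclusion $G\to\hat G$. So \eqref{eq:cocycle} holds by Lemma~\ref{lem:unique}. The summands have orthogonal supports, so each is a projection. If $e,f$ and $efe$ are projections, then $ef=fe$. Hence $\Pi_{12}(\cdot)$ commutes with $\Pi_{23}(\cdot)$.

By Lemma~\ref{lem:unique} again, the flip of $\cM\ovt\cM$ sends $\Pi(\gamma)$ to $\Pi(\gamma^{-1})$. So the slices $(\omega\otimes\mathrm{id})\Pi(\gamma)$, with $\omega\in\cM_*$, generate the same von Neumann algebra $\cA\subseteq\cM$ as the slices $(\mathrm{id}\otimes\omega)\Pi(\gamma)$. Slicing the commutation relation in the first and third factors shows that $\cA$ is commutative. It is $(G\times\Lambda)$-invariant, and $\Pi(\gamma)\in(\cM\ovt\cA)\cap(\cA\ovt\cM)=\cA\ovt\cA$.

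Write $\cA=L^\infty(\Sigma)$, where $\Sigma$ is a standard probability space with a nonsingular action of $G\times\Lambda$. Then $\Pi$ is a measurable map $\psi:\Sigma^2\to\hat G$. Almost everywhere it satisfies
\[\psi(g\lambda s,\lambda s')=g\psi(s,s')\qquad\text{and}\qquad\psi(s,s'')=\psi(s,s')\psi(s',s''),\]
the second identity being \eqref{eq:cocycle}. For almost any $s''$, the map $\varphi=\psi(\cdot,s'')$ is $G$-equivariant, and $\psi(s,s')=\varphi(s)\varphi(s')^{-1}$. Invariance under $\Lambda$ says that $\varphi(\lambda s)^{-1}\varphi(s)$ is essentially a constant $\theta(\lambda)$. Then $\theta$ is a homomorphism, and the indicator functions $f_\gamma$ of the fibers of $\varphi$ form a $\theta$-partition.

Choose $\gamma$ with $f_\gamma\ne0$. The group $N=\ker\theta$ fixes $f_\gamma$, and $\sum_\lambda\Tr(\lambda(q)f_\gamma)$ is finite and nonzero. So $N$ is finite. If $\gamma_1,\dots,\gamma_n\in G\gamma$ lie in distinct left cosets of $\theta(\Lambda)$, then $\sum_{l,\lambda}\lambda(f_{\gamma_l})\le|N|$. Pairing with $q$ gives $n\Tr(f_\gamma)\le|N|\Tr(q)$. Thus $\theta(\Lambda)$ has finite index.
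\end{proof}

\subsection{Group von Neumann algebras}

Let $\Lambda$ be an infinite ICC group, and let $\cH$ be a nonzero finite-index $L(G)$-$L(\Lambda)$-bimodule. The group $G\times\Lambda$ acts on $\cH$ by $\xi\mapsto u_g\xi u_\lambda^*$, hence on $B(\cH)$ by conjugation.

\begin{lemma}\label{lem:bimodule}
There are an injective homomorphism $\theta:\Lambda\to\hat G$ with finite-index image, and an orthogonal decomposition $\cH=\bigoplus_{\gamma\in\hat G}\cH_\gamma$ into finite-dimensional subspaces, such that $u_g\cH_\gamma u_\lambda^*=\cH_{g\gamma\theta(\lambda)^{-1}}$. If $\Lambda=G$, one can take $\theta$ to be the inclusion.
\end{lemma}

\begin{proof}
Let $R$ be the hyperfinite $\mathrm{II}_1$ factor, with the trivial action. Then $B(\cH)\ovt R$ is a coupling; compare \cite{IPR}. Indeed, modules over the factor $L(G)\ovt R^{\mathrm{op}}$ are classified by their dimension. So $\cH\otimes L^2(R)\cong\ell^2(G)\otimes\cE$, where $\cE$ is a right $R$-module of finite dimension. The projection onto $\delta_1\otimes\cE$ is a finite-trace fundamental domain for $G$. The same applies to $\Lambda$.

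Take $\theta$ and $(f_\gamma)$ from Theorem~\ref{theo:partition}, or from Theorem~\ref{theo:self} if $\Lambda=G$. As $\Lambda$ is ICC, $\theta$ is injective. By Lemma~\ref{lem:unique}, the $f_\gamma$ commute with all unitaries of $1\otimes R$. So they are finite-rank projections in $B(\cH)$, and we put $\cH_\gamma=f_\gamma\cH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:W}]
Since $L(\Lambda)$ is a $\mathrm{II}_1$ factor, $\Lambda$ is infinite and ICC. The isomorphism $\alpha$ defines an $L(G)$-$L(\Lambda)$-bimodule $\cH$ with dimensions $t$ and $1/t$. By Lemma~\ref{lem:bimodule}, these dimensions are the integers
\[\sum_{\gamma\in G\backslash\hat G}\dim\cH_\gamma\qquad\text{and}\qquad\sum_{\gamma\in\hat G/\theta(\Lambda)}\dim\cH_\gamma.\]
So $t=1$, and both sums equal $1$. The nonzero summands of $\cH$ are therefore lines, indexed by a single coset $G\gamma=\gamma\theta(\Lambda)$. Thus $\delta(\lambda)=\gamma\theta(\lambda)\gamma^{-1}$ is an isomorphism from $\Lambda$ onto $G$.

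Now $\cH=L^2(L(G))$, with right action through $\alpha$. Let $w\in\cH_\gamma$ be a unit vector. The vectors $u_gw$ are orthonormal, so $ww^*=1$, and $w$ is a unitary of $L(G)$. As $(\delta(\lambda),\lambda)$ preserves $\cH_\gamma$, there is a character $\chi$ with $u_{\delta(\lambda)}w\,\alpha(u_\lambda)^*=\overline{\chi(\lambda)}\,w$. This is the required formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
Apply Lemma~\ref{lem:bimodule} with $\Lambda=G$. For $\rho\in\Z/k\Z$, the space $\cH_\rho$ is a finite-dimensional representation of $\{(\rho(h),h):h\in G\}\cong G$. It is trivial, because finitely generated linear groups are residually finite and $G$ has no nontrivial finite quotient. So $\bigoplus_g\cH_{g\rho}$ is a multiple of $\ell^2(G\rho)$. This proves (1).

In particular, every automorphism of $L(G)$ differs from some $\rho$ by an inner one. For $\rho\ne0$, the bimodule $\ell^2(G\rho)$ has no nonzero central vector by (X4), so $\rho$ is outer. Together with Theorem~\ref{theo:W}, this proves (2).

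Finally, $G$ is ICC and acylindrically hyperbolic \cite{MO}, so $C^*_r(G)$ has a unique tracial state \cite{DGO}. An isomorphism $C^*_r(\Lambda)\to C^*_r(G)$ therefore preserves the canonical traces, and extends to the von Neumann algebras. So (3) follows from Theorem~\ref{theo:W}.
\end{proof}

\appendix
\section{Traces and modules}\label{sec:appendix}

\paragraph*{Fundamental domains.} The following is standard; see \cite{IPR}. For a projection $e$ and a positive element $y$, we write $\Tr(ey)$ for $\Tr(eye)$.

\begin{lemma}\label{lem:trace}
Let a countable group $K$ act on $(\cM,\Tr)$, preserving the trace, with a fundamental domain $p_K$ of possibly infinite trace. Then $\Tr_K=\Tr(p_K\,\cdot\,)$ is a faithful normal trace on $\cM^K$. If $e$ is a projection whose $K$-translates are orthogonal, with sum $\tilde e$, then $\Tr_K(y)=\Tr(ey)$ for every positive $y\in\tilde e\cM^K\tilde e$.
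\end{lemma}

\begin{proof}
For $b\in\tilde e\cM^K\tilde e$, we have
\[\|be\|_2^2=\sum_{g\in K}\|g(p_K)be\|_2^2=\sum_{g\in K}\|p_K\,b\,g^{-1}(e)\|_2^2=\|p_Kb\|_2^2.\]
Taking $e=p_K$ gives the trace property, and taking $b=y^{1/2}$ gives the last assertion. Faithfulness and normality are clear.
\end{proof}

In particular $\Tr_K$ does not depend on $p_K$, so it is preserved by every trace-preserving automorphism which commutes with $K$. If $e$ is a fundamental domain for a product $K\times K'$, then $\tilde e$ is a fundamental domain for $K'$ in $\cM^K$, and $\Tr_K(\tilde e)=\Tr(e)$. In a coupling, the lemma applies to every subgroup $K\subseteq G$, with $p_K=\sum p_{g^{-1}}$, where $g$ runs over representatives of $G/K$.

\paragraph*{Modules.} We use the theory of measurable operators and noncommutative $L^p$-spaces, as in \cite{Ter}. Let $(\cR,\Tr)$ be semifinite. Every separable normal right $\cR$-module $\cK$ has the form $eL^2(\cR\ovt B(\ell^2))(1\otimes e_{11})$. Its commutant is the corner $\cN=e(\cR\ovt B(\ell^2))e$, which we equip with the restricted trace. Vectors $\zeta,\eta\in\cK$ are thus measurable operators, with $\zeta^*\eta\in L^1(\cR)$ and $\eta\zeta^*\in L^1(\cN)$. One has
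\begin{equation}\label{eq:module}
\Tr(\zeta\zeta^*\,\eta\eta^*)=\|\zeta^*\eta\|_2^2\in[0,\infty].
\end{equation}
The elements $\zeta^*\zeta$ and $\zeta\zeta^*$ are the densities of the vector functional of $\zeta$ on $\cR$ and on $\cN$. By polar decomposition, $\zeta^*\zeta=\eta^*\eta$ if and only if $\eta=v\zeta$ for a partial isometry $v\in\cN$ with $v^*v\zeta=\zeta$. The analogous statements hold for left modules.

\begin{lemma}\label{lem:core}
Let $B$ be a self-adjoint $\Tr$-measurable operator affiliated with $\cN$. Let $\cK_0$ be a dense subspace of $\cK$ which is contained in the domain of $B$ and invariant under a weakly dense $*$-subalgebra of $\cR$. Then $\cK_0$ is a core for $B$.
\end{lemma}

\begin{proof}
The closure $B_0$ of $B|_{\cK_0}$ has an $\cR$-invariant graph, so it is affiliated with $\cN$. Then $B_0^*$ is a closed affiliated extension of $B$. A measurable operator has no proper extension of this kind \cite[Chapter~I]{Ter}. So $B_0^*=B$, and $B_0=B$.
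\end{proof}

\end{document}
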